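\documentclass[12pt]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{enumitem,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}

\newcommand{\p}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\core}{\operatorname{Core}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hs}{\mathfrak{h}}

\title[Tameness in irreducible mapping tori]{Subgroup tameness and the membership problem for irreducible mapping tori of free groups}
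\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semi-fibre of a group is a finitely generated free subgroup over which the group is a strictly ascending HNN extension. We show that in a hyperbolic mapping torus of a fully irreducible free group monomorphism, a finitely generated subgroup of infinite index is quasiconvex if and only if it contains no virtual fibre or semi-fibre. This settles the subgroup tameness conjecture for these groups: it holds with ``contains'' in place of ``is'', and this change is needed in every one of them. We also solve their membership problem, and show that none of them is subgroup separable.

The main argument concerns immersions. Automorphisms are reduced to immersions by passing to a subgroup of finite index.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we describe how finitely generated subgroups sit inside irreducible mapping tori of free groups. The model is the subgroup tameness theorem, by which a finitely generated subgroup of a closed hyperbolic $3$-manifold group is either quasiconvex or a virtual fibre (\cite{AgolTame}, \cite{CG}, \cite{Canary}). An analogue for mapping tori of free groups has been conjectured, and we determine in what form it is true. Our description of the subgroups is explicit enough to give an algorithm for their membership problem.

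Let $F$ be a free group of finite rank at least two. The \emph{mapping torus} of a monomorphism $\psi:F\to F$ is the group
\[
M(\psi)=\langle F,t\mid t^{-1}xt=\psi(x),\ x\in F\rangle .
\]
The map $\psi$ is \emph{fully irreducible} if no positive power of it sends a proper non-trivial free factor into a conjugate of that factor. By an \emph{irreducible mapping torus} we always mean a \emph{hyperbolic} group $M(\psi)$ with $\psi$ fully irreducible. Hyperbolicity is automatic if $\psi$ is not surjective \cite{Mut20}, and for an automorphism it means that no non-trivial conjugacy class is periodic \cite{Brinkmann}.

Let $K\leq G$ be non-trivial, finitely generated and free. Suppose that $sKs^{-1}\leq K$, that $\langle K,s\rangle$ is the mapping torus of this monomorphism of $K$, and that $\langle K,s\rangle$ has finite index in $G$. Then $K$ is a \emph{virtual fibre} of $G$ if $sKs^{-1}=K$, and a \emph{virtual semi-fibre} otherwise.

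\p{The Tameness Conjecture}
The following conjecture arose at an AIM workshop and in work of Abdenbi and Wise \cite[Problem 1.5]{AW}. We use Linton's formulation \cite[Section 1.1]{Linton}.

\begin{conjecture}\label{conj}
Every finitely generated subgroup of an irreducible mapping torus is quasiconvex, a virtual fibre, or a virtual semi-fibre.
\end{conjecture}

For $\psi$ an automorphism, Mitra proved this for subgroups of $F$ \cite{Mitra}. Linton proved that finitely generated subgroups of infinite index in an irreducible mapping torus $G$ are themselves locally quasiconvex, and he settled the corresponding question when $F$ has infinite rank \cite{Linton}. These results do not say how a general subgroup is embedded in $G$.

\p{Main results}
Fix a finite presentation complex $X$ for $G$. The cover $X_H$ corresponding to $H\leq G$ contains the Schreier graph of $H$. We write $\core(H)$ for the union of the loops at the base vertex which are labelled by geodesic words, so $H$ is quasiconvex exactly when $\core(H)$ is finite.

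Cutting a finite cover of $X$ along a connected, two-sided, non-separating graph gives a compact space $R$. Copies of $R$ can be glued into a chain $R_0\cup R_1\cup\cdots$, which is one half of an infinite cyclic cover. A \emph{periodic end} of $X_H$ is a closed subset which is isomorphic over $X$ to such a chain, and whose frontier is the graph at the start of the chain.

\begin{thmletter}\label{thm:tame}
Let $H$ be a finitely generated subgroup of an irreducible mapping torus $G$. Then $X_H$ has disjoint periodic ends $E_1,\ldots,E_m$, $m\geq0$, which together contain all but finitely many edges of $\core(H)$. The image of each $\pi_1(E_i)$ in $H$ is a virtual fibre or semi-fibre of $G$.
\end{thmletter}

\begin{corolletter}\label{cor:qc}
A finitely generated subgroup of infinite index in an irreducible mapping torus is quasiconvex if and only if it contains no virtual fibre or semi-fibre.
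\end{corolletter}

We prove Theorem \ref{thm:tame} first for non-surjective $\psi$. The next theorem shows that nothing is lost by doing so.

\begin{thmletter}\label{thm:virtual}
Every irreducible mapping torus has a subgroup of finite index which is the mapping torus of a non-surjective fully irreducible monomorphism.
\end{thmletter}

Virtual semi-fibres are therefore always present, and they force the word ``contains'' in Corollary \ref{cor:qc}. That is, Conjecture \ref{conj} is false as literally stated.

\begin{corolletter}\label{cor:example}
Every irreducible mapping torus has a finitely generated free subgroup which is not quasiconvex, not a virtual fibre and not a virtual semi-fibre. Moreover, no irreducible mapping torus is subgroup separable.
\end{corolletter}

Leary, Niblo and Wise gave examples of free-by-cyclic groups which are not subgroup separable \cite{LNW}, and Kudlinska dealt with polynomially growing monodromies \cite{Kud}. Corollary \ref{cor:example} covers every fully irreducible atoroidal automorphism.

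\p{Distortion and membership}
Without irreducibility, subgroups of hyperbolic free-by-cyclic groups can have Ackermannian distortion \cite{BDR}. Theorem \ref{thm:tame} leaves only two possibilities.

\begin{corolletter}\label{cor:dist}
The distortion of a finitely generated subgroup of an irreducible mapping torus is linear or exponential.
\end{corolletter}

The membership problem for mapping tori of free groups is raised in \cite[Section 1]{Linton}. We solve it in the irreducible case, with the subgroup as part of the input.

\begin{corolletter}\label{cor:member}
Let $G$ be an irreducible mapping torus. There is an algorithm which, given $h_1,\ldots,h_k,g\in G$, decides whether $g\in\langle h_1,\ldots,h_k\rangle$.
\end{corolletter}

\p{Immersions and bounded complexity}
Our plan comes from Ciobanu and Logan's solution of the Post Correspondence Problem for immersions \cite{CL}. They repeatedly pull back Stallings graphs along immersions, show that a certain complexity stays bounded, deduce that the process cycles, and read off the answer from the cycle. We move a graph carrying $H$ forwards and backwards along an immersion and fold. The part which is left exposed has bounded complexity, however long we continue. This gives cuts of bounded size in $X_H$, and a repetition among these cuts gives a periodic end. We use the strategy of \cite{CL}, but none of its theorems.

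Some other ingredients also have precedents. Our Euler characteristic count is a form of the relative rank of Feighn and Handel \cite{FH}, and our weighted count of missing cells is in the spirit of the perimeter of McCammond and Wise \cite{MW}. Bounded cuts play the role that surfaces of bounded area play in \cite{Canary} and \cite{CG}. Liu \cite{Liu} earlier used virtual specialness to control the homology classes of closed orbits in finite covers, as we do for Theorem \ref{thm:virtual}.

\p{Outline of the article}
In Section \ref{sec:immersions} we recall the results we need and describe the mapping torus of an immersion. In Section \ref{sec:pinned} we locate the geodesics between points of a subgroup. In Section \ref{sec:complexity} we bound the complexity of our folded complexes and prove Proposition \ref{prop:narrow}, which is the central result. In Section \ref{sec:ends} we obtain periodic ends from it. In Section \ref{sec:auto} we prove Theorem \ref{thm:virtual}, and in Section \ref{sec:main} we prove Theorem \ref{thm:tame} and Corollaries \ref{cor:qc}, \ref{cor:example} and \ref{cor:dist}. The algorithm is in Section \ref{sec:algorithm}.

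\section{Immersions and their mapping tori}\label{sec:immersions}

Every non-trivial finitely generated subgroup of $M(\psi)$ has a finite two-dimensional classifying space and Euler characteristic $\chi\leq0$ \cite{FH}. As $\chi(M(\psi))=0$, the group $M(\psi)$ is not a free product, and so it is one-ended. We use the following two theorems.

\begin{theorem}[Mutanguha \cite{Mut20}, \cite{Mut21}]\label{thm:mut}
Suppose that $M(\psi)$ is hyperbolic and that $\psi(F)$ lies in no proper free factor. Then $\psi$ is fully irreducible if and only if every non-cyclic finitely generated subgroup of $M(\psi)$ with $\chi=0$ has finite index.
\end{theorem}

An \emph{immersion} $f:\Gamma\to\Gamma$ of a finite graph is a locally injective map sending vertices to vertices. Its \emph{transition matrix} has entries $a(e,e')$, the number of times $f(e)$ crosses $e'$. The \emph{Whitehead graph} at a vertex joins two directions if some path $f^k(e)$ takes the turn between them.

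\begin{theorem}[Reynolds \cite{Rey}, Mutanguha \cite{Mut20}]\label{thm:rey}
A non-surjective fully irreducible monomorphism is represented by an immersion with irreducible transition matrix and connected Whitehead graphs.
\end{theorem}

We first record how fibres and semi-fibres will be recognised.

\begin{lemma}\label{lem:recognise}
Let $K\neq1$ be a finitely generated subgroup of an irreducible mapping torus. If $sKs^{-1}\leq K$ and no positive power of $s$ lies in $K$, then $K$ is a virtual fibre or semi-fibre, and $\langle K,s\rangle$ has finite index.
\end{lemma}

\begin{proof}
Every element of the ascending HNN extension of $K$ by $s$ has the form $s^{-i}ks^j$, so this extension maps isomorphically to $\langle K,s\rangle$. It is non-cyclic with $\chi=\chi(K)-\chi(K)=0$, so it has finite index by Theorem \ref{thm:mut}.

It remains to show that $K$ is free. As a finitely presented subgroup of a two-dimensional hyperbolic group, $K$ is hyperbolic \cite{Gersten}. Conjugation by $s$ sends each one-ended Grushko factor of $K$ into a $K$-conjugate of such a factor. So if $K$ is not free, then $s'As'^{-1}\leq A$ for some one-ended factor $A$ and some $s'\in Ks^n$, $n\geq1$. Equality holds because one-ended torsion-free hyperbolic groups are co-Hopfian \cite{Sela}. But a finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension two is free \cite{Bieri}, a contradiction.
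\end{proof}

\p{The flow}
Until the end of Section \ref{sec:complexity}, $f:\Gamma\to\Gamma$ is an immersion given by Theorem \ref{thm:rey} and $G=M(\psi)$. The Perron--Frobenius theorem gives $\lambda>1$, lengths $|e|$ and weights $\mu(e)>0$ with
\begin{equation}\label{eq:PF}
\sum_{e'}a(e,e')|e'|=\lambda|e|,\qquad \sum_{e}\mu(e)a(e,e')=\lambda\mu(e').
\end{equation}
We scale so that $1\leq|e|\leq\ell$ for all $e$, and take $f$ to stretch uniformly by $\lambda$.

Let $M$ be $\Gamma\times[0,1]$, with metric $\lambda^{2s}dx^2+ds^2$, and with $(x,1)$ glued to $(f(x),0)$. Its \emph{horizontal} edges are those of $\Gamma$. It has a \emph{vertical} edge from each vertex $v$ to $f(v)$, and for each horizontal edge $e$ it has a $2$-cell with \emph{bottom} $e$ and top $f(e)$. The universal cover $\tM$ has a metric $d$ with $\delta$-slim triangles.

The components of the preimage of $\Gamma$ in $\tM$ are trees, which we call \emph{fibres}. Lengths of segments in a fibre are always measured in that tree. The coordinate $s$ lifts to a \emph{level} function $\lev:\tM\to\R$, and increasing it defines a semiflow whose trajectories are geodesics. We write $f$ also for the time-one map. Since $f$ is an immersion, it embeds each fibre in a fibre of the next level and multiplies lengths by $\lambda$. We use two facts repeatedly; the first holds by continuity and the second by cocompactness.
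\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A connected set on which $\lev\leq n$, $n\in\Z$, flows into a single fibre of level $n$.
\item\label{F2} The distance between two points within a fibre is bounded in terms of their distance in $\tM$.
\end{enumerate}
Identifying points which flow to a common point gives a map $\pr:\tM\to T$. By \ref{F1}, $T$ is an increasing union of fibres, and so is a real tree. The map $\pr$ is injective on each fibre and sends path-connected sets to subtrees.

\begin{lemma}\label{lem:near}
Each point $z$ of a geodesic $[x,y]$ in $\tM$ is within $\delta$ of $\pr^{-1}[\pr x,\pr y]$.
\end{lemma}

\begin{proof}
Let $q$ be the point of $[\pr x,\pr y]$ nearest to $\pr z$. Then $z$ lies on a subsegment $[a,b]$ with $\pr a=\pr b=q$. The points $a$ and $b$ flow to a common point, which gives a geodesic triangle whose other two sides lie in $\pr^{-1}(q)$.
\end{proof}

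The next lemma says that a long path has essentially one pullback. It is a geometric version of the stability of pullbacks in \cite{MutImm}.

\begin{lemma}\label{lem:merge}
There is an integer $c$ with the following property. If $\sigma,\sigma'$ are segments of length $1/2$ in fibres of the same level and $\pr\sigma=\pr\sigma'$, then $f^c\sigma=f^c\sigma'$.
\end{lemma}

\begin{proof}
Let $a,b$ and $a',b'$ be corresponding endpoints, and let $\Delta\geq4\delta+1$ be an integer. By \ref{F2} there is an $i$, independent of $\sigma$, with $d(f^ia,f^ib)>2\Delta$. Choose $j\geq i$ with $f^j\sigma=f^j\sigma'$. The trajectories of length $j$ from the four endpoints, together with $[a,b]$ and $[a',b']$, form a geodesic hexagon. So $f^ia$ is within $\Delta$ of the trajectory of $b$, $a'$ or $b'$. Comparing levels and using the choice of $i$ excludes $b$. By \ref{F1}, $f^{i+\Delta}\sigma$ and $f^{i+\Delta}\sigma'$ then lie in the same fibre, on which $\pr$ is injective.
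\end{proof}

\section{Geodesics and pinned segments}\label{sec:pinned}

In this section we locate the geodesics between points of a finitely generated subgroup $H\leq G$. Write $M_H=H\backslash\tM$. Choose a finite connected subgraph $Y_0$ of its $1$-skeleton which contains a horizontal edge and for which $\pi_1(Y_0)\to H$ is onto. The preimage $\cY\subseteq\tM$ of $Y_0$ is connected. Let $\cH$ be the union of all geodesics between vertices of $\cY$.

A point of $T$ is \emph{special} if it is the median of the projections of three vertices of $\cY$, not necessarily distinct. The tree $\pr\cY$ is spanned by these projections, so all of its branch points are special. A segment in a fibre is \emph{pinned} if both of its endpoints project to special points. A \emph{flag} is an oriented segment of length $1$ in a fibre which projects into $\pr\cY$, and whose initial point projects to a special point. We write $(\cdot|\cdot)$ for the Gromov product.

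\begin{lemma}\label{lem:tripod}
Let $x,y$ be vertices of $\cY$ and $z\in[x,y]$. There is a vertex $u$ of $\cY$ with $|(u|y)_x-d(x,z)|\leq\ell$. Hence $z$ is within a uniform distance $D_0$ of all three sides of a geodesic triangle $xyu$.
\end{lemma}

\begin{proof}
As $u$ moves along an edge path in $\cY$ from $x$ to $y$, the product $(u|y)_x$ moves from $0$ to $d(x,y)$ in steps of size at most $\ell$.
\end{proof}

\begin{lemma}\label{lem:flag}
There is a constant $D$ such that every $z\in\cH$ is within $D$ of $\cY$ or of the initial point of a flag.
\end{lemma}

\begin{proof}
Let $z\in[x,y]$ and take $u$ from Lemma \ref{lem:tripod}. By Lemma \ref{lem:near}, the ball of radius $D_0+\delta$ about $z$ projects to a subtree which meets all three sides of the tripod spanned by $\pr x,\pr y,\pr u$. This subtree contains the median, so the ball contains a point $z^*$ with $\pr z^*$ special.

Fix an integer $k\geq D_0+3\delta+2$. Let $V$ be the fibre of level $\lceil\lev z\rceil+k$ into which $z$ and $z^*$ flow, and let $V'$ be the fibre $\lceil\delta\rceil$ steps further on. We claim that if $z$ is far enough from $\cY$, then the subtree $V'\cap\pr^{-1}(\pr\cY)$ contains a segment of length $1$. There are three cases.

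If $\cY$ meets $V$, then a point of $\cY\cap V$ is far from the image of $z^*$ in $V$, and the claim follows. If all of $\cY$ flows into $V$, use the image of a horizontal edge of $\cY$. Otherwise, by connectedness, no point of $\cY$ flows into $V$. By \ref{F1}, $[x,y]$ then meets $V$ on both sides of $z$, in points $a,b$ with $d(a,b)\geq2k$. Lemma \ref{lem:near} gives points within $\delta$ of $a$ and $b$ which project into $\pr\cY$. These reach $V'$ in time at most $2\delta+1$, so their images are at least $2k-6\delta-2\geq1$ apart. This proves the claim.

After boundedly many further steps the subtree contains a segment of length $2$. It then contains a flag which starts at the image of $z^*$.
\end{proof}

\begin{proposition}\label{prop:pinned}
There is a constant $L\geq\lambda$ such that every $z\in\cH$ is within $L$ of $\cY$ or of a pinned segment with length in $[5\ell,L]$.
\end{proposition}

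\begin{proof}
We choose a large constant $r$ below, and assume that $d(z,\cY)>r+D$. Consider all flags which start in the ball $B(z,r+D)$. They flow into one fibre $V$, of level $\lceil\lev z+r+D\rceil$. By \ref{F2}, their images span a subtree whose diameter and distance from $z$ are bounded in terms of $r$. If this subtree contains a pinned segment of length at least $1/4$, we flow the segment for a bounded time and are done. Suppose that it does not.

We first show that $\cH\cap B(z,r)$ lies near a few trajectories. The images of the flags have length at least $1$, and their initial points are pairwise less than $1/4$ apart in $V$. Let $q$ be one of these initial points. Each image $\omega$ crosses the sphere of radius $1/4$ about $q$ in $V$ exactly once, and at least half of $\omega$ lies beyond the crossing. This sphere has at most $\kappa$ points, where $\kappa$ is the largest valence in $\Gamma$.

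Suppose that the images of two flags $\sigma,\sigma'$, with $\lev\sigma\leq\lev\sigma'$, cross the sphere at the same point. They cannot diverge at or beyond this point. Indeed, the point of divergence would project to a branch point of $\pr\cY$, and joining it to $q$ would give a pinned segment of length at least $1/4$. So a subsegment of $\sigma'$ of length $1/2$ projects into $\pr\sigma$. By Lemma \ref{lem:merge}, both flags flow into the same fibre of level $\lev\sigma'+c$. There the images of their initial points are less than $\lambda^c$ apart. Hence $\sigma'$ starts within $c+\lambda^c$ of the trajectory of the initial point of $\sigma$.

For each crossing point, take a flag $\sigma$ of least level. By Lemma \ref{lem:flag}, $\cH\cap B(z,r)$ lies within $D'=D+c+\lambda^c$ of at most $\kappa$ geodesic rays. Note that $D'$ does not depend on $r$.

We now show that this is impossible. Let $z\in[x,y]$, let $s$ be large, and put $r=(2\kappa+3)s$. For $1\leq i\leq2\kappa+1$ let $z_i\in[z,y]$ be at distance $is$ from $z$, and let $u_i$ be the vertex given for $z_i$ by Lemma \ref{lem:tripod}. Since $d(z_i,u_i)\geq2s$, there is a point $w_i\in[x,u_i]$ with $d(x,w_i)=d(x,z_i)+s$, and $w_i\in\cH\cap B(z,r)$.

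Apply tree approximation to the geodesics from $x$ to $y,u_1,\ldots,u_{2\kappa+1}$. Up to an additive error independent of $s$, the $w_i$ are the tips of segments of length $s$ attached to $[x,y]$ at the distinct points $z_i$. So $(w_i|w_k)_{w_j}>3D'$ for all distinct $i,j,k$, once $s$ is large. But three of the $w_i$ lie within $D'$ of one geodesic ray, and the Gromov product based at the middle one is at most $3D'$.
\end{proof}

\section{Complexity of folded complexes}\label{sec:complexity}

A set $C$ of vertices in a connected graph of bounded valence is \emph{narrow} if there is a constant $b$ such that every finite subset of $C$ lies in a finite set of vertices $U$ with at most $b$ edges leaving $U$. In this section we prove the following.

\begin{proposition}\label{prop:narrow}
If $\psi$ is fully irreducible and not surjective, and $H\leq M(\psi)$ is finitely generated, then $\core(H)$ is narrow in the Schreier graph of $H$.
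\end{proposition}

If boundedly many edges leave $U$, then a neighbourhood of $U$ of fixed radius differs from $U$ in boundedly many vertices. It follows that narrowness is preserved by taking bounded neighbourhoods and by quasi-isometries. It is also preserved by adding finitely many vertices, and by taking images under covering maps, since an edge leaving the image of $U$ lifts to an edge leaving $U$.

\p{The transition graph}
Let $\cG_H$ be the directed graph whose vertices are the horizontal edges of $M_H$, with one arrow $e\to e'$ for each occurrence of $e'$ in $f(e)$.

\begin{lemma}\label{lem:flux}
The natural map $\cG_H\to M_H$ is a quasi-isometry. Moreover, the number of arrows entering a finite set of vertices of $\cG_H$ is at most a constant times the number of arrows leaving it.
\end{lemma}

\begin{proof}
For the first statement it suffices to show that the transition graph of $\tM$ is connected, as $G$ acts on it freely and cocompactly. If two edges in a fibre form a turn which lies over an edge of a Whitehead graph, then some edge of $\tM$ flows over both of them. The Whitehead graphs are connected, so all edges of a fibre lie in one component. The arrows join each fibre to the next.

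Give an arrow $e\to e'$ the weight $\mu(e)|e'|$. By \eqref{eq:PF}, the total weights leaving and entering a vertex $e$ are both $\lambda\mu(e)|e|$. So the total weights leaving and entering a finite set are equal. The weights take finitely many values, all positive.
\end{proof}

We therefore need finite sets of edges which are almost invariant under $f$. Fix finitely many pinned segments $\sigma_i$ with lengths in $[5\ell,L]$, and in each of them choose three consecutive edges $e_i^-e_ie_i^+$. For the rest of the section, \emph{bounded} means bounded independently of the family $(\sigma_i)$.

\p{The folded complex}
In a complex mapping combinatorially to $M_H$, call a vertex \emph{exposed} if no vertical edge starts at it. Call a horizontal edge \emph{exposed} if it is not the bottom of a $2$-cell.

Choose a finite connected subgraph $\cY_1\subseteq\cY$ which contains triples of vertices witnessing that the $\sigma_i$ are pinned. Choose a fibre $V$ into which $\cY_1$ and all the $\sigma_i$ flow. Let $Q$ be the union of the trajectories to $V$ from the points of $\cY_1$ and of the paths $e_i^-e_ie_i^+$. This is a finite subcomplex of $\tM$. The image of $\cY_1$ in $V$ is a tree containing the image of each $\sigma_i$, so it equals $Q\cap V$. The flow retracts $Q$ onto this tree, so $Q$ is contractible.

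Let $N$ be an integer greater than the time any point of $\cY_1$ takes to reach $V$. To each vertex $u$ of $Y_0$ attach a new vertical path of length $N$, and call its end $f^N(u)$. To each horizontal edge $e$ of $Y_0$ attach a new disc, made of $2$-cells whose bottoms are the edges of $e,f(e),\ldots,f^{N-1}(e)$. The disc is glued along $e$ and the two new vertical paths, and its remaining side is the reduced path $f^N(e)$. The resulting complex $P$ maps to $M_H$ and deformation retracts to $Y_0$.

Join $Q$ to $P$ by identifying one vertex of $\cY_1$ with its image in $Y_0$. Fold the $1$-skeleton until it immerses in $M_H$ \cite{Stallings}. Two $2$-cells with the same bottom now have the same boundary path, and we identify them. Call the result $Y$. The map $\pi_1(Y_0)\to\pi_1(Y)$ is onto, so
\begin{equation}\label{eq:chi}
\chi(Y)\geq1-b_1(Y)\geq\chi(Y_0).
\end{equation}
By uniqueness of path lifting, the folds identify $\cY_1$ and its trajectories with their counterparts in $P$. By the choice of $N$, no cell of $Q$ is exposed in $Y$. Hence every exposed cell of $Y$ is a vertex $f^N(u)$ or lies on a path $f^N(e)$.

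Let $B$ be the graph of vertices and horizontal edges of $Y$, and let $A\subseteq B$ be the subgraph of cells which are not exposed. The flow gives a locally injective map $\phi:A\to B$ which stretches by $\lambda$. Valences are measured in $B$.

Call a vertex a \emph{node} if it lies in $A$, is one of the $f^N(u)$, or has valence other than $2$. The nodes divide the exposed edges into \emph{arcs}. (There is no exposed circle without nodes, as it would contain the endpoints of a path $f^N(e)$.) The number of arcs is our complexity. Let $n_0$ and $n_1$ be the numbers of vertices and edges of $Y_0$.

\begin{lemma}\label{lem:arcs}
There are at most $3n_1$ arcs.
\end{lemma}

\begin{proof}
The vertices and edges of $A$ are in bijection with the vertical edges and $2$-cells of $Y$. So $-\chi(Y)$ is the number of exposed edges minus the number of exposed vertices. This equals the number $a$ of arcs minus the number of exposed nodes.

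Let $k$ be the number of exposed nodes other than the $f^N(u)$. Each of these is interior to a reduced path, so it has valence at least $3$, and all its edges are exposed. Thus $3k\leq2a$. By \eqref{eq:chi}, $a-k-n_0\leq n_1-n_0$, and so $a\leq3n_1$.
\end{proof}

Follow each end of an arc, and each vertex of $Y_0$, under iteration of $\phi$. If it reaches the interior of an arc, subdivide the arc at that vertex. From now on ``arc'' refers to the subdivided arcs, of which there are at most $9n_1+n_0$.

\p{Width}
For $x\in B$, put $w(x)=\lambda^{-j}|\alpha|$ if $\phi^j(x)$ is defined and lies in the interior of an arc $\alpha$, where $j\geq0$. Put $w(x)=0$ if there is no such $j$. Then $w(\phi x)=\lambda w(x)$ for $x\in A$.

\begin{lemma}\label{lem:width}
\leavevmode
\begin{enumerate}
\item\label{w1} The function $w$ vanishes at the ends of arcs, on the trajectories of the vertices of $Y_0$, and at vertices of valence at least $3$.
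\item\label{w2} Let $x$ lie on a locally injective path $\beta$ in $B$, with $\phi^j(x)$ interior to an arc $\alpha$. As we move from $x$ along $\beta$ in either direction, $\phi^j$ remains defined and runs along $\alpha$ until $\beta$ ends or an end of $\alpha$ is reached.
\item\label{w3} We have $w\leq L$ on the image of each $e_i$ in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{w1}) The first two cases hold by the subdivision. A vertex of valence at least $3$ which meets no exposed edge is sent by $\phi$ to a vertex of valence at least $3$. One which does meet an exposed edge is the end of an arc.

(\ref{w2}) Take the maximal interval about $x$ which $\phi^j$ maps into the interior of $\alpha$, and let $y$ be an endpoint of its closure. As $A$ is closed, $\phi^j(y)$ is defined. Suppose that it is interior to $\alpha$. By (\ref{w1}), none of $y,\ldots,\phi^{j-1}(y)$ is the end of an arc, so none lies in the frontier of $A$ in $B$. Then $\phi^j$ is defined near $y$, and by maximality $y$ is an end of $\beta$.

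(\ref{w3}) Suppose that $\sigma_i$ reaches $V$ in $n$ steps. Each end of $f^n\sigma_i$ is a branch point of the tree $Q\cap V$ or lies on the trajectory of a vertex of $\cY_1$. By (\ref{w1}), $w$ vanishes at both ends of the corresponding path in $B$. By (\ref{w2}), $w\leq\lambda^n|\sigma_i|$ on this path. As $\phi^n$ is defined on $e_i$, we get $w\leq|\sigma_i|\leq L$ there.
\end{proof}

Let $W$ be the set of edges $e$ of $B$ such that $w\leq L$ on $e$, and $e$ is the middle edge of a reduced path $e^-ee^+$ in $B$. Let $\overline W$ be its image in $M_H$. This is a finite set, and it contains the images of the $e_i$.

\begin{lemma}\label{lem:invariant}
For all but boundedly many $e\in\overline W$, every edge of $f(e)$ lies in $\overline W$.
\end{lemma}

\begin{proof}
Let $e\in W$. If $e^-ee^+$ lies in $A$ and $w\leq L/\lambda$ on $e$, then $\phi(e^-ee^+)$ is reduced and every edge of $\phi(e)$ lies in $W$. We count the images of the other edges $e\in W$.

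If $e$ is exposed, it lies in an arc of length at most $L$. If $e$ is not exposed but $e^-$ or $e^+$ is, then $e$ meets the end of an arc. By Lemma \ref{lem:arcs}, boundedly many edges are of these two kinds.

Finally, suppose that $L/\lambda<w(x)\leq L$ for some $x\in e$, with $\phi^j(x)$ interior to $\alpha$. These inequalities determine $j$ from $\alpha$. Cut $\alpha$ into at most $2L$ consecutive pieces of length $\lambda^j/2$, ignoring any remainder. Since $w(x)>1$ and $|e^\pm|\geq1$, Lemma \ref{lem:width}(\ref{w2}) gives a subpath of $e^-ee^+$ of length $1$ which contains $x$ and which $\phi^j$ maps into $\alpha$. Its image contains a whole piece. So $e$ is within $1$ of a segment of length $1/2$ which flows onto that piece in $j$ steps.

Fix a lift of the piece to $\tM$. All such segments lift to segments which flow onto it. By Lemma \ref{lem:merge} these have the same image under $f^c$, so they lie in one ball of radius $c+1$. Each of the boundedly many pieces therefore accounts for boundedly many edges of $M_H$.
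\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:narrow}]
Choose an edge $e_i$ as above in every pinned segment with length in $[5\ell,L]$. By Lemmas \ref{lem:flux} and \ref{lem:invariant}, the images of these edges form a narrow set in $\cG_H$. By Proposition \ref{prop:pinned}, the image of $\cH$ lies in a bounded neighbourhood of the union of this set and $Y_0$. The result follows from Lemma \ref{lem:flux} and the stability of quasigeodesics.
\end{proof}

\section{Periodic ends}\label{sec:ends}

In this section we show that cuts of bounded size must repeat. Here $G$ is any irreducible mapping torus, and we triangulate its presentation complex $X$. Given a finite set $U$ of vertices of $X_H$, take the midpoints of the edges leaving $U$ and join them in pairs across the triangles. The components of the resulting graph are finite and two-sided, and are called \emph{tracks} \cite{Dunwoody}.

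\begin{lemma}\label{lem:end}
Let $H$ be finitely generated with $\core(H)$ narrow, and let $\rho$ be an embedded ray in $\core(H)$. Then a tail of $\rho$ lies in a periodic end $E$, which can be chosen to miss any given compact set. The image of $\pi_1(E)$ in $H$ is a virtual fibre or semi-fibre.
\end{lemma}

\begin{proof}
Let $C$ be a finite connected subcomplex which contains the given compact set and the start of $\rho$, and for which $\pi_1(C)\to H$ is onto. Choose finite sets $U_n$ containing the first $n$ vertices of $\rho$, each with at most $b$ edges leaving it. The ray starts in $U_n$ and eventually stays outside it, so it crosses some track $\tau_n$ of $U_n$ an odd number of times. The $\tau_n$ have bounded size and leave every compact set.

For large $n$ the track $\tau_n$ misses $C$. Every loop then crosses it an even number of times, so it separates $X_H$. Let $E_n$ be the closure of the side which does not contain $C$. It contains a tail of $\rho$. After passing to a subsequence, $\tau_{n+1}$ lies in the interior of $E_n$, and hence so does $E_{n+1}$.

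The track $\tau_n$ splits $H$ as an amalgam of the images of the fundamental groups of its two sides, over the image $K_n$ of $\pi_1(\tau_n)$. The factor coming from the side of $C$ is all of $H$, so the image of $\pi_1(E_n)$ equals $K_n$. Thus a component $\widetilde E_n$ of the preimage of $E_n$ in $\widetilde X$ is one of the two sides of a single lift of $\tau_n$, and $E_n=K_n\backslash\widetilde E_n$. We choose the $\widetilde E_n$ to be nested, so $K_{n+1}\leq K_n$.

Up to isomorphism over $X$, there are finitely many tracks of bounded size with a chosen side. So $\tau_i$ and $\tau_j$ are isomorphic in this sense for some $i<j$. The isomorphism lifts to an element $s\in G$ with
\[
s\widetilde E_i=\widetilde E_j\subsetneq\widetilde E_i,\qquad sK_is^{-1}=K_j\leq K_i.
\]
As $K_i$ preserves $\widetilde E_i$, it contains no positive power of $s$. It is finitely generated because $\tau_i$ is finite. It is non-trivial, since otherwise a compact track would divide the one-ended space $\widetilde X$ into two unbounded sets. By Lemma \ref{lem:recognise}, $K_i$ is a virtual fibre or semi-fibre and $\langle K_i,s\rangle$ has finite index.

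Let $R$ be the region between $\tau_i$ and $\tau_j$. Gluing these two tracks together turns $R$ into a connected cover of $X$ with group $\langle K_i,s\rangle$, so $R$ is compact. The element $s$ induces an isomorphism $E_i\to E_j$ over $X$, and $E_i=R\cup E_j$. Iterating gives an infinite chain of copies of $R$ which is open and closed in $E_i$. So $E_i$ is a periodic end.
\end{proof}

\begin{proposition}\label{prop:ends}
If $H$ is finitely generated and $\core(H)$ is narrow, then the conclusion of Theorem \ref{thm:tame} holds for $H$.
\end{proposition}

\begin{proof}
Let $E_1,\ldots,E_m$ be disjoint periodic ends given by Lemma \ref{lem:end}, so each contains a ray in $\core(H)$. A finite set containing the initial vertices of these rays is left by each of them, so $m\leq b$. Take $m$ maximal. Only finitely many edges meet the frontiers of the $E_i$. So if infinitely many edges of the connected graph $\core(H)$ lie outside the $E_i$, then K\"onig's lemma gives a ray outside them. Lemma \ref{lem:end} puts a tail of this ray in a periodic end which misses the frontiers of the $E_i$, and hence misses the $E_i$. This contradicts maximality.
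\end{proof}

\section{From automorphisms to immersions}\label{sec:auto}

In this section we prove Theorem \ref{thm:virtual}. Let $\psi$ be a fully irreducible automorphism with $G=M(\psi)$ hyperbolic, and let $\nu:G\to\Z$ be the projection with kernel $F$.

Choose expanding irreducible train track maps $f_+$ and $f_-$ for $\psi$ and $\psi^{-1}$ \cite{BH}. Form their mapping tori $M_\pm$ as in Section \ref{sec:immersions}. Both have fundamental group $G$, and we fix an equivariant quasi-isometry $\theta:\tM_-\to\tM_+$. We orient levels by $\nu$, so the flow raises the level in $\tM_+$ and lowers it in $\tM_-$. A \emph{flow line} is a bi-infinite trajectory, and is a geodesic. Two quasigeodesics are \emph{parallel} if they have the same endpoints in $\partial G$. We shall find a closed orbit of one flow which the other flow cannot follow, and then detect this difference in the homology of a finite cover.

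\p{Comparing the two flows}
Let $T_\pm$ be the attracting trees of $\psi^{\pm1}$, and $\overline T_\pm$ their completions. There is a map $\mathcal Q:\partial F\to\overline T_\pm\cup\partial T_\pm$ such that $u_ix\to\mathcal Q(\xi)$ in the observers' topology whenever $x\in T_\pm$ and $u_i\in F$ tend to $\xi$ \cite{CHL}. Closed balls are closed in this topology.

Let $\Omega_\pm\subseteq\overline T_\pm$ be the set of points with at least two preimages under $\mathcal Q$. Coulbois and Hilion \cite{CH} proved that at least one of $\Omega_+$ and $\Omega_-$ is totally disconnected, unless $\psi$ is induced by a surface homeomorphism. Hyperbolicity excludes that case. After replacing $\psi$ by $\psi^{-1}$ if necessary, we may assume that $\Omega_+$ contains no arc.

\begin{lemma}\label{lem:orbit}
Some $g\in G$ with $\nu(g)>0$ translates a flow line of $\tM_+$ which is parallel to no flow line of $\tM_-$.
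\end{lemma}

\begin{proof}
Let $\lambda$ be the stretch factor of $f_+$. The tree $T_+$ is the limit of the fibres of $\tM_+$, with the fibre of level $n$ scaled by $\lambda^{-n}$. The resulting map $\pr:\tM_+\to T_+$ is $F$-equivariant, constant on trajectories and injective on horizontal edges. It sends a set of bounded diameter near level $n$ to a set of diameter $O(\lambda^{-n})$.

Suppose that the lemma fails. Let $e$ be an edge of level $0$ in $\tM_+$, and let $x\in e$. Points on periodic flow lines are dense in $e$, and parallel flow lines are uniformly close. Taking a limit, we obtain a flow line $(y_n)$ of $\tM_-$, with $y_n$ at level $n$, such that $\theta(y_n)$ is uniformly close to $f_+^n(x)$ for $n\geq0$.

Every point of a fibre of $\tM_-$ lies on a legal line, that is, a line on which all powers of $f_-$ are injective. Take one through $y_m$, flow it down, and take a diagonal limit as $m\to\infty$. This gives legal lines $l_n\ni y_n$ with $f_-(l_{n+1})=l_n$. As the flow is $F$-equivariant, all the $l_n$ have the same two endpoints $\xi\neq\xi'$ in $\partial F$.

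For $y\in l_n$ and $m$ large, the preimage of $y$ in $l_m$ is within $1$ of $y_m$. Summing a geometric series along the trajectory from that preimage to $y$, we see that $\pr\theta(y)$ is within $O(\lambda^{-n})$ of $\pr x$, uniformly in $y$. Choose $u_i\in F$ tending to $\xi$, with $u_iy_n$ uniformly close to $l_n$. The points $u_i\pr\theta(y_n)$ lie in a closed ball of radius $O(\lambda^{-n})$ about $\pr x$, and so $\mathcal Q(\xi)$ does too. Letting $n\to\infty$ gives $\mathcal Q(\xi)=\pr x$, and likewise $\mathcal Q(\xi')=\pr x$. Hence the arc $\pr e$ lies in $\Omega_+$, a contradiction.
\end{proof}

\p{A virtual homomorphism}
The group $G$ acts freely and cocompactly on a CAT(0) cube complex $Z$ \cite{HagenWise}. Its quasiconvex subgroups are therefore separable (\cite{Agol}, \cite{HaglundWise}), and so are all finite products of quasiconvex subgroups \cite{Minasyan}. After replacing the element $g$ of Lemma \ref{lem:orbit} by a positive power, there is a half-space $\hs$ of $Z$ with $g\hs\subsetneq\hs$ \cite{CS}. The stabiliser $S$ of $\hs$ is quasiconvex, and it acts cocompactly on the hyperplane $\partial\hs$.

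\begin{lemma}\label{lem:omega}
For every $\varepsilon>0$ there are a finite-index subgroup $G'\leq G$ containing $g$ and a homomorphism $\omega:G'\to\Z$ such that $\omega(g)\geq1$, while $|\omega(x)|\leq\varepsilon|\nu(x)|$ for every $x\in G'$ which translates a flow line of $\tM_-$.
\end{lemma}

\begin{proof}
Fix an equivariant quasi-isometry from $\tM_-$ to the vertex set of $Z$. Say that a half-space \emph{cuts} a segment of a trajectory of $\tM_-$ if it contains the image of exactly one endpoint.

We claim that there is a $J$ such that no segment is cut by both $\hs$ and $g^j\hs$ when $|j|>J$. No positive power of $g$ lies in $S$, so the limit set of $S$ misses the fixed points $g^{\pm\infty}$. Hence $g^{\pm i}\partial\hs$ converges to $g^{\pm\infty}$. If the claim fails, then for every $i$ some segment is cut by both $g^{-i}\hs$ and $g^i\hs$. These segments subconverge to a flow line with endpoints $g^{\pm\infty}$, contrary to Lemma \ref{lem:orbit}.

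Let $C$ be the number of half-spaces $\mathfrak b$ with $g^J\hs\subseteq\mathfrak b\subseteq\hs$, and choose an integer $n\geq C/\varepsilon$. Choose a vertex $o\in\hs\setminus g\hs$. Let $r$ bound both $d(o,go)$ and the distance between the images of the ends of any segment of length $n$.

Only finitely many double cosets $SaS$ satisfy $d(\partial\hs,a\partial\hs)\leq r$. As $S\langle g\rangle S$ is separable, there is a finite-index normal subgroup $N$ such that any of these double cosets which meets $NS\langle g\rangle S$ lies in $S\langle g\rangle S$. Put $G'=N\langle g\rangle$, and let $\mathcal B$ be the $G'$-orbit of $\hs$. If $a\in G'$ and $d(\partial\hs,a\partial\hs)\leq r$, then $a\in S\langle g\rangle S$. Hence any two members of $\mathcal B$ whose hyperplanes are within $r$ of each other have the form
\begin{equation}\label{eq:nested}
y\hs,\quad yg^j\hs\qquad(y\in G,\ j\in\Z).
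\end{equation}
In particular they are nested.

For vertices $u,v$ of $Z$ put $c(u,v)=\sum_{\mathfrak b\in\mathcal B}(1_{\mathfrak b}(v)-1_{\mathfrak b}(u))$. This sum is finite, additive and $G'$-invariant. So $\omega(x)=c(u,xu)$ does not depend on $u$ and defines a homomorphism on $G'$. The half-space $g\hs$ contributes $1$ to $c(o,go)$. Every other contributing half-space is nested with it, and so contributes with the same sign. Thus $\omega(g)\geq1$.

The members of $\mathcal B$ which cut a given segment of length $n$ form a chain. Its extreme members are as in \eqref{eq:nested} with $|j|\leq J$, so it has at most $C$ members. If $x\in G'$ translates a flow line, then $x^n$ moves a point of that line across $|\nu(x)|$ such segments. Hence $n|\omega(x)|\leq C|\nu(x)|$.
\end{proof}

\p{Cones of sections}
Let $\Sigma(G')\subseteq H^1(G';\R)\setminus\{0\}$ be the cone over the Bieri--Neumann--Strebel invariant. It is open, and a non-zero integral class $\eta$ has finitely generated kernel exactly when $\eta$ and $-\eta$ both lie in $\Sigma(G')$ \cite{BNS}.

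\begin{theorem}[Dowdall--Kapovich--Leininger \cite{DKL}]\label{thm:DKL}
Let $G'$ be the mapping torus of an automorphism represented by an expanding irreducible train track map. The classes which are positive on every closed orbit of the flow form an open convex cone with finitely many rational faces, and this cone is a connected component of $\Sigma(G')$. Each primitive integral class in the cone is the projection to $\Z$ of a splitting of $G'$ as the mapping torus of a monomorphism of a finitely generated free group.
\end{theorem}

We now prove Theorem \ref{thm:virtual}.

\begin{proof}[Proof of Theorem \ref{thm:virtual}]
We may assume that $\psi$ is an automorphism. Apply Lemma \ref{lem:omega} with $\varepsilon<1/\nu(g)$. The spaces $G'\backslash\tM_\pm$ are the mapping tori of lifts of powers of $f_\pm$. These lifts are expanding train track maps. They represent fully irreducible automorphisms by Theorem \ref{thm:mut}, and so they are irreducible. Let $\mathcal C_\pm$ be their cones, so $\nu\in\mathcal C_+\cap(-\mathcal C_-)$.

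The class $\nu'=\omega(g)\nu-\nu(g)\omega$ vanishes on $g$, so $\nu'\notin\mathcal C_+$. By the choice of $\varepsilon$, it is negative on every closed orbit of $G'\backslash\tM_-$, so $\nu'\in-\mathcal C_-$. The segment from $\nu$ to $\nu'$ therefore meets the boundary of $\mathcal C_+$ in a rational class $\eta\in-\mathcal C_-$. As $\mathcal C_+$ is a component of an open set, $\eta\notin\Sigma(G')$.

The class $-\eta$ gives a splitting $G'\cong M(\psi')$ whose kernel is not finitely generated, so $\psi'$ is not surjective. If the image of $\psi'$ lies in a proper free factor, restricting to that factor changes neither the mapping torus nor this kernel. After finitely many such restrictions, Theorem \ref{thm:mut} shows that $\psi'$ is fully irreducible.
\end{proof}

\section{Subgroups of irreducible mapping tori}\label{sec:main}

We now prove Theorem \ref{thm:tame} and its geometric corollaries.

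\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $G'$ be given by Theorem \ref{thm:virtual}, and put $H'=H\cap G'$. By Proposition \ref{prop:narrow}, the core of $H'$ in $G'$ is narrow. By quasi-isometry, so is its core in $G$. The Schreier graph of $H'$ in $G$ finitely covers that of $H$, and $\core(H)$ lies in a bounded neighbourhood of the image of $\core(H')$. So $\core(H)$ is narrow, and Proposition \ref{prop:ends} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qc}]
If $H$ contains no virtual fibre or semi-fibre, then $m=0$ in Theorem \ref{thm:tame} and $H$ is quasiconvex. Conversely, let $H$ be quasiconvex and contain a virtual fibre or semi-fibre $K$, with stable letter $s$. For each $n$, the conjugates $s^iHs^{-i}$ with $0\leq i\leq n$ all contain the infinite group $s^nKs^{-n}$. Quasiconvex subgroups have finite height \cite{GMRS}, so $s^j\in H$ for some $j>0$. Then $H$ contains $\langle K,s^j\rangle$, which has finite index.
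\end{proof}

Next we show that Conjecture \ref{conj} has to be amended.

\begin{proof}[Proof of Corollary \ref{cor:example}]
By Theorem \ref{thm:virtual}, $G$ has a finite-index subgroup $M(\psi)=\langle F,t\rangle$ with $K=\psi(F)\neq F$. In any finite quotient, the images of $K$ and $F$ are conjugate and nested, and so are equal. Thus $K$ is not separable.

As $K$ and $F$ have the same rank, $K$ has infinite index in $F$. By M.~Hall's theorem, $K$ is a proper free factor of a finite-index subgroup of $F$. So there is an $x\in F$ with $\langle K,x^{-1}Kx\rangle=K*x^{-1}Kx$. Put $g=tx$, so that $g^{-1}Fg=x^{-1}Kx$. By induction on $n$, the subgroups
\[
K,\quad g^{-1}Kg,\quad\ldots,\quad g^{-n}Kg^n,\quad g^{-n-1}Fg^{n+1}
\]
generate their free product. Hence $H=\langle K,g\rangle=K*\langle g\rangle$ is free, and so it has infinite index. It contains the virtual semi-fibre $K$, so it is not quasiconvex by Corollary \ref{cor:qc}.

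If $H$ were a virtual fibre or semi-fibre, it would be killed by a surjection $\eta:G_1\to\Z$, where $G_1\geq H$ has finite index in $G$. Choose $j>0$ with $t^j\in G_1$. The finite-index subgroup $\langle K,t^j\rangle$ contains $F$, which $t^j$ conjugates into $K$, so $\eta(F)=0$. Since $g^j\in t^jF$, we also have $\eta(t^j)=0$. So $\eta$ vanishes on a subgroup of finite index, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dist}]
A quasiconvex subgroup is undistorted, and any other finitely generated subgroup of a hyperbolic group is at least exponentially distorted \cite{Kapovich}. It remains to give an exponential upper bound.

Join each vertex of $\core(H)$ to the base vertex by a path, choosing the paths periodically in each $E_i$. Each edge then determines an element of $H$. Fix $i$, and let $K\leq H$ and $s$ be the group and shift of $E_i$, conjugated to the base vertex. An edge in the $j$th block of $E_i$ determines an element $s^jks^{-j}$, with $k$ in a fixed finite subset of $K$. Conjugation by $s$ is an endomorphism of $K$, so the length of this element in $H$ is at most exponential in $j$. By Theorem \ref{thm:tame}, a geodesic loop of length $n$ uses only edges from a fixed finite set and from the first $O(n)$ blocks of the $E_i$.
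\end{proof}

\section{Algorithm for the membership problem}\label{sec:algorithm}

Theorem \ref{thm:tame} gives a finite description of the relevant part of the Schreier graph, and our algorithm searches for it. Let $\mathcal L$ be the language of shortlex geodesics of $G$. This is an automatic structure \cite{ECHLPT}. So for each $h\in G$ we can compute a synchronous automaton accepting the pairs $(u,v)\in\mathcal L^2$ with $v=uh$ in $G$, and such pairs fellow travel.

A \emph{periodic graph} is a folded, based graph, labelled by the generators of $G$, with vertex set $V_0\sqcup(V_1\times\{1,2,\ldots\})$ for finite sets $V_0,V_1$. The \emph{depth} of a vertex is its second coordinate, or $0$ on $V_0$. We require that edges change depth by at most $1$, and that the edges between vertices of positive depth are invariant under shifting depth. Periodic graphs can be enumerated.

Given $h_1,\ldots,h_k$, a \emph{certificate} is a periodic graph $C$ together with an integer $D$, satisfying the following condition.
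\begin{quote}
If $u,v\in\mathcal L$ satisfy $v=uh_i^{\pm1}$ in $G$, and $u$ labels a based loop in $C$, then so does $v$. Moreover, the depths of the two loops differ by at most $D$ at all times, the shorter loop waiting at its end.
\end{quote}
This condition is decidable. A one-counter automaton can store the depth along $u$ in its counter, and follow $v$ relative to $u$ in its finite control until the condition is violated. It then only has to finish reading the pair and check that $u$ closes up. So the violating pairs form an effectively given context-free language, whose emptiness can be tested.

\begin{proof}[Proof of Corollary \ref{cor:member}]
Let $H=\langle h_1,\ldots,h_k\rangle$, and run the following two searches in parallel.
\begin{enumerate}
\item Enumerate the elements of $H$. If $g$ appears, answer ``yes''.
\item Enumerate the certificates $(C,D)$. If the word of $\mathcal L$ representing $g$ does not label a based loop in $C$, answer ``no''.
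\end{enumerate}
By induction from the empty word, every word of $\mathcal L$ representing an element of $H$ labels a based loop in every certificate. So both answers are correct.

By Theorem \ref{thm:tame}, some periodic subgraph $C$ of the Schreier graph of $H$ contains $\core(H)$. Depth, extended by zero outside the periodic ends, is a Lipschitz function on the Schreier graph. So by fellow travelling, $(C,D)$ is a certificate for large $D$. All based loops in $C$ represent elements of $H$. Hence the second search stops whenever $g\notin H$.
\end{proof}

\end{document}
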